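\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step} #1. #2\par\smallskip\noindent}

\title[Non-equilibrium fluctuations of zero-range processes]{Non-equilibrium fluctuations of attractive zero-range processes in every dimension via a two-scale expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
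We prove that the density fluctuations of the symmetric zero-range process, started from an arbitrary continuous positive profile, converge to the Gaussian process predicted by fluctuating hydrodynamics. The result holds in every dimension and for every nondecreasing Lipschitz jump rate. It also holds for weakly nonlinear rates that depend on the direction of the jump, whose stationary states are not explicit. For these we derive the direction-dependent structure factor, and hence the long-range correlations, predicted by Garrido, Lebowitz, Maes and Spohn. The proof transfers to particle systems the combination of vertical derivatives and an $H^1$ two-scale expansion used by Gloria, Neukamm and Otto in stochastic homogenization.
\end{abstract}

\maketitle

\section{Introduction}

We prove a central limit theorem for the density of a nonlinear conservative particle system far from equilibrium, with no restriction on the dimension. We begin with the model and the classical results about it.

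Let $\T_N=(\Z/N\Z)^d$ and $\T=(\R/\Z)^d$. A configuration $\eta$ assigns to each $x\in\T_N$ a number of particles $\eta(x)$. Given rates $g_1,\dots,g_d$ with $g_i(0)=0$, the zero-range process $(\eta_t)$ on the diffusive time scale has generator $N^2L$, where
\[
Lf(\eta)=\sum_{x}\sum_{i=1}^d\sum_\pm g_i(\eta(x))\big(f(\eta-\delta_x+\delta_{x\pm e_i})-f(\eta)\big).
\]
In the classical case $g_1=\dots=g_d=g$, the process is reversible for the product measures with marginals
\begin{equation}\label{theta}
\theta_\alpha(k)=\frac1{Z_\alpha}\,\frac{\Phi(\alpha)^k}{g(1)\cdots g(k)},
\end{equation}
where the fugacity $\Phi(\alpha)$ is chosen so that $\theta_\alpha$ has mean $\alpha$. The empirical density converges to the solution of $\partial_t\rho=\sum_i\partial_i^2\Phi(\rho)$, see \cite{KL}. The next order is described by the fluctuation field
\[
Y^N_t(G)=N^{-d/2}\sum_{x\in\T_N}G(\tfrac xN)\big(\eta_t(x)-\E\eta_t(x)\big),\qquad G\in C^\infty(\T).
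\]
In equilibrium, Brox and Rost \cite{BR} showed that the fluctuation field converges to a generalized Ornstein--Uhlenbeck process.

Out of equilibrium, the limit is expected to solve the hydrodynamic equation linearized around $\rho$ and driven by a conservative noise \cite{Spohn}. To prove this is a long-standing problem, see \cite[Chapter~11]{KL} and the introduction of \cite{JM}. Models whose correlation functions satisfy closed equations, such as symmetric exclusion, can be treated in every dimension \cite{Rav}. For nonlinear diffusion in $d=1$, Ferrari, Presutti and Vares \cite{FPV} treated the rate $g(k)=1_{k\ge1}$, and Chang and Yau \cite{CY} treated Ginzburg--Landau models. Jara and Menezes \cite{JM} reached $d\le3$ for weakly asymmetric exclusion by a sharp relative entropy estimate. For $d\ge 3$ their entropy bound is $N^{d-2}$, and it has to be small compared with $N^{d/2}$, so the method stops at $d=4$.

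Less is known when the stationary states are not explicit, a situation singled out as a challenge in \cite{CGT}. It occurs, in general, as soon as the $g_i$ are not proportional. Garrido, Lebowitz, Maes and Spohn \cite{GLMS}, and Grinstein, Lee and Sachdev \cite{GLS}, predicted that anisotropic conservative dynamics without detailed balance generically have non-summable stationary correlations. To our knowledge, this has been verified only for models with closed correlation equations, or order by order in perturbation theory.

We work in the following setting.
\begin{enumerate}[(a)]
\item The process is \textbf{attractive}. With $a_i(k):=g_i(k+1)-g_i(k)$, we assume one of two conditions:
\begin{itemize}
\item[(A)] $g_1=\dots=g_d=g$, $g(1)>0$, and $a:=a_i$ satisfies $0\le a\le\Lambda<\infty$;
\item[(B)] $|a_i(k)-1|\le\kappa$ for all $i$ and $k$, where $\kappa=\kappa(d)\in(0,\frac1{10d}]$ is fixed in Lemma~\ref{L:B}.
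\end{itemize}
Condition (A) involves no smallness and allows $a$ to vanish.
\item The initial state is a \textbf{product measure} with marginals $\theta_{\rho_0(x/N)}$, where $\rho_0:\T\to(0,\infty)$ is continuous. In case (A), $\theta_\alpha$ is given by \eqref{theta}. In case (B), it is the Poisson law of mean $\alpha$. Its variance is denoted by $\sigma(\alpha)$.
\end{enumerate}

\begin{theo}\label{T}
Let $d\ge1$ and assume {\rm(A)} or {\rm(B)}. There are $\Phi_1,\dots,\Phi_d\in C^1([0,\infty))$ with $\Phi_i'>0$, all equal to $\Phi$ in case {\rm(A)}, such that the following holds for every $\rho_0$ and every $T<\infty$.

The empirical density converges in probability to the continuous solution of
\begin{equation}\label{hydro}
\partial_t\rho=\sum_i\partial_i^2\Phi_i(\rho),\qquad\rho|_{t=0}=\rho_0.
\end{equation}
The field $Y^N$ converges in law in $D([0,T];\mathcal D'(\T))$, and its covariances converge, to those of the centered Gaussian process $Y$ with
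\begin{equation}\label{cov}
\E\big[Y_t(G)Y_{t'}(G')\big]=\int_\T\sigma(\rho_0)\,\bar u_0\bar u_0'+2\sum_i\int_0^{t\wedge t'}\!\!\int_\T\Phi_i(\rho)\,\partial_i\bar u\,\partial_i\bar u'.
\end{equation}
Here $\bar u$ solves
\begin{equation}\label{ubar}
\partial_s\bar u+\sum_i\Phi_i'(\rho)\,\partial_i^2\bar u=0\quad\text{on }[0,t]\times\T,\qquad\bar u_t=G,
\end{equation}
and $\bar u'$ is associated with $(t',G')$ in the same way.
\end{theo}

Formula \eqref{cov} says that $Y$ solves
\[
\partial_tY=\sum_i\partial_i^2\big(\Phi_i'(\rho)Y\big)+\sum_i\partial_i\big(\sqrt{2\Phi_i(\rho)}\,\xi_i\big)
\]
with independent space-time white noises $\xi_i$. Letting time tend to infinity gives the steady state.

\begin{coro}\label{C}
Assume {\rm(B)}. Let $\eta$ be distributed according to the stationary measure on $\T_N$ with $n_N$ particles, where $n_N/N^d\to\alpha>0$. For every $G\in C^\infty(\T)$, its fluctuation field $Y^N(G)$ converges in law, with convergence of the variance, to a centered Gaussian of variance $\sum_{k\in\Z^d\setminus\{0\}}S_\alpha(k)|\hat G(k)|^2$, where
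\begin{equation}\label{S}
S_\alpha(k)=\frac{\sum_i\Phi_i(\alpha)k_i^2}{\sum_i\Phi_i'(\alpha)k_i^2}.
\end{equation}
Suppose in addition that $d\ge2$ and that $\lim_{k\to\infty}g_1(k)/g_2(k)$ exists and differs from $g_1(1)/g_2(1)$. Then $S_\alpha(e_1)\ne S_\alpha(e_2)$ on a nonempty open set of densities. For these densities there are no constants $c_N$ and no $c\in\ell^1(\Z^d)$ such that
\begin{equation}\label{sum}
|\operatorname{Cov}(\eta(0),\eta(x))-c_N|\le c(x)\qquad\text{for all $N$ and }x\in(-\tfrac N2,\tfrac N2]^d.
\end{equation}
\end{coro}

An example is $g_1(k)=k+\kappa1_{k\ge1}$ with $g_i(k)=k$ for $i\ge2$. The constants $c_N$ allow for the correlation caused by fixing the number of particles.

The idea of the proof comes from Gloria, Neukamm and Otto \cite{GNO}. They subtract a two-scale expansion from the solution of a random elliptic equation and apply a covariance estimate to the remainder. This succeeds because the vertical derivative of the remainder, that is, its response to a local change of the randomness, is governed by the gradient of the remainder, which is small. Here we subtract from $Y^N_t(G)$ its expected linear approximation. The vertical derivative of the difference with respect to one jump is the gradient of the homogenization error of a linear parabolic equation, whose coefficients are generated by the particle system. A two-scale expansion shows that this gradient is small. The law of $\eta_t$ is never approximated globally by a product measure, which is why the dimension plays no role.

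Homogenization of a linearized equation was used for equilibrium fluctuations of gradient interface models in \cite{NS,GOS}. Vertical derivatives of two-scale remainders are also the basis of the theory of fluctuations in stochastic homogenization \cite{DGO}. Other borrowed tools are credited where they are used.

\begin{rem}
The field is centered at its mean. For $d\ge4$ one cannot center it at $\rho$: already for independent particles, $\E\eta_t-\rho_t$ is of order $N^{-2}$. We do not prove that the two centerings are equivalent for $d\le3$, and we obtain no rate of convergence. Attractiveness is essential to the method.
\end{rem}

\subsection*{Notation}
\begin{itemize}
\item $\nabla_{\pm i}v(x)=N(v(x\pm e_i)-v(x))$, $\nabla=(\nabla_{+i})_{i\le d}$, $\Delta_i=N(\nabla_{+i}+\nabla_{-i})$ and $\Delta=\sum_i\Delta_i$. Continuum derivatives are written $\partial_i$. Functions on $\T$ are evaluated at $x/N$.
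\item $\langle v,w\rangle=N^{-d}\sum_xv(x)w(x)$, and $|v|_q$ is the corresponding $L^q$-norm.
\item $\|v\|_q=(\E\int|v_s|_q^q\,ds)^{1/q}$, the integral being over the subinterval of $[0,T]$ on which $v$ is defined.
\item $\A=\sum_ia_i(\eta_s(x))\Delta_i$, and $p=d+3$.
\item $\lesssim$ means $\le$ up to a constant independent of $N$.
\end{itemize}

\section{The ensemble, its stationary states and the corrector}

This section collects the probabilistic ingredients. All lemmas are proved in the appendix.

\subsection{Vertical derivatives and the variance estimate}
Fix $t\le T$. For deterministic bounded $G$ and $\phi_i$, consider the observable
\begin{equation}\label{F}
F=N^{d/2}\Big(\langle G,\eta_t\rangle+\sum_i\int_0^t\langle\phi_{i,s},g_i(\eta_s)\rangle\,ds\Big).
\end{equation}
For each trajectory of the process, let $u$ solve the linear equation
\begin{equation}\label{u}
(\partial_s+\A)u=-\sum_i\phi_i\,a_i(\eta_s)\quad\text{on }[0,t]\times\T_N,\qquad u_t=G.
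\end{equation}
Since $a_i\ge0$, this equation obeys the maximum principle. The value $u_s$ depends only on the trajectory after time $s$. Let $U_s(x,\zeta)$ be the expectation of $u_s(x)$ for the process started from $\zeta$ at time $s$.

For a deterministic bounded field $w$, let $M(w)$ be the compensated jump martingale that starts at $0$ and jumps by $N^{-d/2}(w_s(y)-w_s(x))$ when a particle moves from $x$ to $y$ at time $s$. Its predictable bracket at time $t$ is
\begin{equation}\label{bracket}
\sum_{i,\pm}\int_0^t\big\langle g_i(\eta_s),|\nabla_{\pm i}w_s|^2\big\rangle\,ds.
\end{equation}

\begin{lemma}\label{L:var}
We have
\begin{equation}\label{vd}
\E[F\,|\,\eta_0=\zeta+\delta_x]-\E[F\,|\,\eta_0=\zeta]=N^{-d/2}U_0(x,\zeta).
\end{equation}
For any initial law whose particle number has a finite second moment,
\begin{multline}\label{dyn}
\E\big(F-\E[F|\eta_0]-M_t(w)\big)^2\\
=\E\int_0^tN^{-d}\sum_{x,i,\pm}g_i(\eta_s(x))\,\big|\nabla_{\pm i}\big(U_s(\cdot,\eta_s-\delta_x)-w_s\big)(x)\big|^2ds.
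\end{multline}
For the product initial law,
\begin{equation}\label{init}
\Var\big(\E[F|\eta_0]-Y_0^N(w_0)\big)\lesssim\E|u_0-w_0|_2^2,
\end{equation}
and in case {\rm(A)}
\begin{equation}\label{varA}
\Var\big(F-Y_0^N(w_0)-M_t(w)\big)\lesssim\E|u_0-w_0|_2^2+\|\nabla(u-w)\|_2^2.
\end{equation}
\end{lemma}

The right-hand side of \eqref{dyn} is not the norm of a single gradient, because the configuration $\eta_s-\delta_x$ changes with $x$. In case (A), a monotonicity property of the law of $\eta_s$ removes this difficulty and gives \eqref{varA}. In case (B) we use regularity instead.

\subsection{Stationary states and local equilibrium}
Consider the process with generator $L$ on $\Z^d$. A \emph{state} is a stationary, translation-invariant measure of finite density.

\begin{lemma}\label{L:states}
For each $\alpha\ge0$ there is exactly one spatially ergodic state $\nu_\alpha$ of density $\alpha$. These states are stochastically ordered, and every state is a mixture of them.
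\end{lemma}

We define $\Phi_i(\alpha)=\int g_i(\eta(0))\,d\nu_\alpha$. In case (A), $\nu_\alpha$ is the product of the $\theta_\alpha$, and $\Phi_i=\Phi$ is smooth with $\Phi'>0$. In case (B), the ordering shows that $\alpha\mapsto\Phi_i(\alpha)-\alpha$ is $\kappa$-Lipschitz.

Let $\mathbf P_\alpha$, with expectation $\mathbf E_\alpha$, be the law of the stationary process on $\R\times\Z^d$ with marginal $\nu_\alpha$. Space-time shifts are denoted by $\tau_{r,x}$. A \emph{local functional} is a bounded measurable function $\Psi$ of the trajectory in a bounded space-time box. On the torus we set
\[
\Psi^N(s,x)=\Psi\big(\eta_{s+\cdot/N^2}(x+\cdot)\big),
\]
with the convention $\eta_s=\eta_0$ for $s<0$.

\begin{lemma}\label{L:LE}
Start from the product initial law, or, in case {\rm(B)}, from the measure of Corollary~\ref{C}, for which we put $\rho\equiv\alpha$. Let $t\le T$, let $\phi$ and $H$ be continuous, and let $\Psi$ be a vector of local functionals. Then, as $N\to\infty$,
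\begin{align}
\int_0^t\langle\phi_s,g_i(\eta_s)\rangle\,ds&\to\int_0^t\!\!\int_\T\phi\,\Phi_i(\rho)\qquad\text{in }L^1,\label{LLN}\\
\E\int_0^tN^{-d}\sum_xH\big(s,\tfrac xN,\Psi^N(s,x)\big)ds&\to\int_0^t\!\!\int_\T\mathbf E_{\rho(s,y)}H(s,y,\Psi)\,dy\,ds.\label{LE}
\end{align}
Moreover, $\alpha\mapsto\mathbf E_\alpha\Psi$ is continuous.
\end{lemma}

\subsection{Corrector and homogenized coefficient}
Equation \eqref{u} is in non-divergence form, so its first corrector appears at order $N^{-2}$, as in \cite{PV}. Following Varadhan's treatment of non-gradient systems (see \cite[Chapter~7]{KL}), we solve the corrector equation only approximately, by local functionals.

Let $\mathcal C$ be the linear span of the functionals $\chi=\int\psi(r)\,\Psi\circ\tau_{r,0}\,dr$, with $\Psi$ local and $\psi\in C_c^\infty(\R)$. For $\chi\in\mathcal C$ define the local functional
\[
\cL\chi=\frac d{dr}\Big|_{r=0}\chi\circ\tau_{r,0}+\sum_ja_j(\eta_0(0))\big(\chi\circ\tau_{0,e_j}+\chi\circ\tau_{0,-e_j}-2\chi\big).
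\]
For smooth $\phi$, the discrete product rule gives, uniformly over trajectories,
\begin{equation}\label{leib}
(\partial_s+\A)\big(N^{-2}\chi^N\phi\big)=\phi\,(\cL\chi)^N+O(N^{-1}).
\end{equation}

\begin{lemma}\label{L:corr}
We have $\Phi_i\in C^1([0,\infty))$ and $\Phi_i'(0)=g_i(1)$. For all $\alpha\ge0$ and all $i$,
\[
\inf_{\chi\in\mathcal C}\big\|\cL\chi+a_i(\eta_0(0))-\Phi_i'(\alpha)\big\|_{L^p(\mathbf P_\alpha)}=0.
\]
\end{lemma}

Thus the homogenized coefficient of the linearized equation is the derivative of the hydrodynamic coefficient.

\section{Proofs of Theorem~\ref{T} and Corollary~\ref{C}}

\subsection*{Structure of the proof and auxiliary estimates on the linearized equation}
By Lemma~\ref{L:var}, the main task is to show that $u$ is close to $\bar u$ in $H^1$. The error of the two-scale expansion solves a problem of the form
\begin{equation}\label{z}
(\partial_s+\A)z=-r\quad\text{on }[0,t]\times\T_N,\qquad z_t=0,
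\end{equation}
with $r$ small in $L^p$. We need one stability estimate for each of the two cases. Neither requires $r$ to be adapted. The first is annealed, because in case (A) the coefficient may vanish for long times.

\begin{lemma}\label{L:A}
Assume {\rm(A)}, with the product initial law. The solution of \eqref{z} satisfies
\begin{equation}\label{A1}
\E|z_0|_2^2+\|\nabla z\|_2^2\lesssim\|r\|_p^2.
\end{equation}
If $r=a(\eta)f$, then also
\begin{equation}\label{A2}
\|\Delta z\|_1\lesssim\|f\|_2.
\end{equation}
The constants depend only on $d$, $g$, $T$ and an upper bound for $\rho_0$.
\end{lemma}

The second estimate is quenched.

\begin{lemma}\label{L:B}
There is $\kappa(d)\in(0,\frac1{10d}]$ such that, for arbitrary measurable coefficients with $|a_i-1|\le\kappa$, the solution of \eqref{z} satisfies
\begin{align}
|z_s|_\infty+|\nabla z_s|_\infty&\lesssim(t-s)^{\frac1{2p}}\Big(\int_s^t|r|_p^p\Big)^{\frac1p},\label{B1}\\
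\sum_i\int_s^t|\Delta_iz|_{2p}^{2p}&\lesssim\int_s^t|r|_{2p}^{2p},\label{B2}
\end{align}
with constants depending only on $d$ and $T$. If $(\partial_s+\A)u=0$ on $(-\infty,t]$ and $u_t=G$ is smooth, then
\begin{equation}\label{B3}
|\nabla u_s|_\infty\le C(d,G)\,e^{-c(d)(t-s)}\qquad\text{for all }s\le t.
\end{equation}
\end{lemma}

A field that is uniformly $O(N^{-2})$ has gradient $O(N^{-1})$. By the maximum principle, the same holds for the solution of the homogeneous equation with such a terminal value. Hence \eqref{A1} and \eqref{B1} remain valid, up to an error that vanishes as $N\to\infty$, if $z_t=O(N^{-2})$.

\subsection*{Proof of Theorem~\ref{T}}
Dynkin's formula reads
\begin{equation}\label{dynkin}
\langle G,\eta_t\rangle=\langle G,\eta_0\rangle+\sum_i\int_0^t\langle\Delta_iG,g_i(\eta_s)\rangle\,ds+N^{-d/2}M_t(G).
\end{equation}
Together with \eqref{LLN} and \eqref{bracket}, it gives the law of large numbers.

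The proof of the central limit theorem has five steps. Steps 1 and 2 concern the two-scale expansion. Step 3 turns it into a linearization of the fluctuation field. Steps 4 and 5 give the finite-dimensional distributions and tightness. In Steps 1--3 we fix $t$ and $G$, and $u$ solves \eqref{u} with $\phi_i=0$.

\step1{Construction of the expansion.}
The coefficients of \eqref{ubar} are continuous and positive. By the $L^p$ theory of parabolic equations \cite{Krylov}, there is a unique solution in the space $W^{1,2}_p$ of functions with one time derivative and two space derivatives in $L^p$. Since $p>d+2$, the functions in this space and their spatial gradients are continuous, with suprema controlled by the norm. Given $\e\in(0,1)$, choose a smooth $w$ with $w_t=G$ and $\|w-\bar u\|_{W^{1,2}_p}\le\e$.

By Lemma~\ref{L:corr}, the continuity of $\rho$, $\Phi_i'$ and $\alpha\mapsto\mathbf E_\alpha\Psi$, and compactness, there are a finite smooth partition of unity $(\psi_k)$ on $[0,t]\times\T$ and $\chi_{ik}\in\mathcal C$ such that
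\begin{equation}\label{chi}
\big\|\cL\chi_{ik}+a_i(\eta_0(0))-\Phi_i'(\rho(s,y))\big\|_{L^p(\mathbf P_{\rho(s,y)})}\le\e\qquad\text{for }(s,y)\in\operatorname{supp}\psi_k.
\end{equation}
Set
\[
z=u-w-N^{-2}\sum_{i,k}\chi_{ik}^N\,\psi_k\,\partial_i^2w.
\]
Then $z_t=O(N^{-2})$. By \eqref{leib}, $(\partial_s+\A)z=-r_1-r_2+O(N^{-1})$, where
\begin{align*}
r_1&=\partial_sw+\sum_i\Phi_i'(\rho)\,\partial_i^2w,\\
r_2&=\sum_{i,k}\psi_k\,\partial_i^2w\,\big((\cL\chi_{ik})^N+a_i(\eta)-\Phi_i'(\rho)\big).
\end{align*}

\step2{Estimate of the error in $H^1$.}
The function $r_1$ is deterministic and continuous, and $\limsup_N\|r_1\|_p\le C\e$ by \eqref{ubar}. By \eqref{LE} and \eqref{chi},
\[
\limsup_N\|r_2\|_p\le\e\sum_i\|\partial_i^2w\|_{L^p}\le C\e.
\]
Here $C$ does not depend on $\e$. We apply \eqref{A1} or \eqref{B1} and note that $u-w-z=O(N^{-2})$. Letting $N\to\infty$ and then $\e\to0$, we obtain
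\begin{align}
\E|u_0-\bar u_0|_2^2+\|\nabla(u-\bar u)\|_2^2&\to0&&\text{in case (A)},\label{HA}\\
\E\sup_{s\le t}\big(|u_s-\bar u_s|_\infty+|\nabla(u_s-\bar u_s)|_\infty\big)^p&\to0&&\text{in case (B)}.\label{HB}
\end{align}

\step3{Linearization of the fluctuation field.}
We claim that
\begin{equation}\label{lin}
Y^N_t(G)-Y^N_0(\bar u_0)-M_t(\bar u)\to0\qquad\text{in }L^2.
\end{equation}
The left-hand side is centered. In case (A), the claim follows from \eqref{varA} and \eqref{HA}.

In case (B), by \eqref{init} and \eqref{HB}, it suffices to show that \eqref{dyn} tends to zero for $w=\bar u$. Couple the processes started at time $s$ from $\zeta$ and from $\zeta-\delta_x$ so that they always differ by one particle. Let $\A,\A'$ be their operators and $u,u'$ the corresponding solutions. Then
\[
(\partial_s+\A)(u'-u)=(\A-\A')u',
\]
and at each time the right-hand side is supported on one site. By H\"older's inequality and \eqref{B2} for $u'-G$, its space-time $L^p$-norm is $\lesssim N^{-d/(2p)}$. So \eqref{B1} gives
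\[
\big|\nabla U_s(\cdot,\zeta-\delta_x)-\nabla U_s(\cdot,\zeta)\big|_\infty\lesssim N^{-d/(2p)}
\]
uniformly in $s$, $x$ and $\zeta$. Since $g_i(k)\le2k$ and mass is conserved, Jensen's inequality bounds \eqref{dyn} by a constant times
\[
\E\Big[\langle1,\eta_0\rangle\Big(N^{-d/p}+\sup_s|\nabla(u_s-\bar u_s)|_\infty^2\Big)\Big].
\]
This tends to zero by the Cauchy--Schwarz inequality and \eqref{HB}, because $p\ge4$.

\step4{Finite-dimensional distributions.}
Given $(t_j,G_j)_{j\le n}$, let $\bar u$ now be the sum of the corresponding solutions of \eqref{ubar}, each extended by zero after $t_j$. By \eqref{lin},
\[
\sum_jY^N_{t_j}(G_j)=Y_0^N(\bar u_0)+M_T(\bar u)+o(1)\qquad\text{in }L^2.
\]
The first term is a sum of independent variables. By Lyapunov's theorem it is asymptotically Gaussian with variance $\int\sigma(\rho_0)\bar u_0^2$.

The jumps of $M(\bar u)$ are $O(N^{-1-d/2})$. By \eqref{LLN}, its bracket at time $t$ converges in $L^1$ to $2\sum_i\int_0^t\int\Phi_i(\rho)(\partial_i\bar u)^2$. Martingales with uniformly vanishing jumps, whose brackets converge in probability to a continuous deterministic function, converge in law to the continuous Gaussian martingale with that bracket \cite[Chapter~VIII]{JS}. These hypotheses survive conditioning on events in $\sigma(\eta_0)$ of probability bounded below, so the two terms are asymptotically independent. They are also orthogonal, and their variances converge. This proves convergence of the finite-dimensional distributions and of the covariances to \eqref{cov}.

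\step5{Tightness.}
By Mitoma's theorem \cite{Mitoma}, it suffices to prove tightness of the real-valued process $Y^N(G)$ for each smooth $G$. By \eqref{dynkin},
\[
Y_t^N(G)=Y_0^N(G)+M_t(G)+I_t,
\]
where $I$ is continuous and centered. The martingale converges as in Step~4. By Kolmogorov's criterion, it remains to find $\gamma>0$ such that
\begin{equation}\label{kolm}
\E(I_t-I_{t'})^2\lesssim h^{1+\gamma}\qquad\text{for }h=t-t'>0.
\end{equation}
The increment is the centered version of \eqref{F} with no terminal term and with $\phi_i=1_{[t',t]}\Delta_iG$. The corresponding solution of \eqref{u} satisfies $|u|\lesssim h$, by the maximum principle. We use Lemma~\ref{L:var} with $w=0$.

In case (A), \eqref{A2} gives $\|\Delta u\|_1\lesssim h^{1/2}$. Summation by parts yields $\|\nabla u\|_2^2\lesssim h\|\Delta u\|_1\lesssim h^{3/2}$, and \eqref{kolm} follows from \eqref{varA}.

In case (B), \eqref{B1} gives $|\nabla u_s|_\infty\lesssim h^{3/(2p)}$ for $s\ge t'-h$. For $s<t'-h$, apply \eqref{B1} on $[s,t']$ to the field $\frac{t'-\cdot}{t'-s}\,u$, whose source is $O(h/(t'-s))$. This gives
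\[
|\nabla u_s|_\infty\lesssim h\,(t'-s)^{\frac3{2p}-1}.
\]
Both bounds hold for every trajectory, hence also for $U_s(\cdot,\zeta)$ with any $\zeta$. Their squares integrate to $O(h^{1+3/p})$. Now \eqref{dyn} and \eqref{init} give \eqref{kolm}.\qed

\subsection*{Proof of Corollary~\ref{C}}
The chain with $n_N$ particles is finite and irreducible. Run it in its stationary measure for all real times, and let $F=Y_t^N(G)$. At fixed $N$ we have $\E[F|\eta_{-t'}]\to0$ as $t'\to\infty$. Subtract \eqref{dyn} on $[0,t]$ from \eqref{dyn} on $[-t',t]$, both with $w=0$, and use \eqref{B3}. This gives
\[
\Var\E[F|\eta_0]\le Ce^{-2ct},
\]
with $C$ independent of $N$ and $t$.

Lemma~\ref{L:LE} covers the stationary initial law. Hence Steps 1 and 2, and the estimate of \eqref{dyn} in Step~3, show that $F-\E[F|\eta_0]-M_t(\bar u)\to0$ in $L^2$. By Step~4, $M_t(\bar u)$ is asymptotically Gaussian with variance
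\[
\sum_{k\ne0}S_\alpha(k)\,|\hat G(k)|^2\Big(1-e^{-8\pi^2t\sum_i\Phi_i'(\alpha)k_i^2}\Big).
\]
The law of $F$ does not depend on $t$. Letting $t\to\infty$ proves the first assertion.

Next, $S_\alpha(e_1)=S_\alpha(e_2)$ if and only if $(\Phi_1/\Phi_2)'(\alpha)=0$. By Lemma~\ref{L:corr}, $\Phi_1/\Phi_2\to g_1(1)/g_2(1)$ as $\alpha\to0$. Let $b=\lim_kg_1(k)/g_2(k)$. For each $\e>0$ we have $|g_1(k)-bg_2(k)|\le\e k+C_\e$, so $\Phi_1/\Phi_2\to b$ as $\alpha\to\infty$. Therefore the continuous function $(\Phi_1/\Phi_2)'$ does not vanish identically.

Finally, for $k\neq0$, translation invariance and the convergence of variances give
\[
\sum_x\big(\operatorname{Cov}(\eta(0),\eta(x))-c_N\big)e^{2\pi\mathrm i k\cdot x/N}\to S_\alpha(k).
\]
Under \eqref{sum}, dominated convergence would force $S_\alpha(e_1)=S_\alpha(e_2)$.\qed

\appendix

\section{Proofs of the auxiliary lemmas}

Each of the following proofs uses only those that precede it. Fix $\alpha_+\ge\max\rho_0$. In case (A), write $\varphi_+=\Phi(\alpha_+)<\sup g$, and let $\nu$ be the product of the $\theta_{\alpha_+}$ on $\T_N$.

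\subsection{Proof of Lemma~\ref{L:var}}

\step1{The vertical derivative.}
Given the trajectory $\eta$, let a walk $X$ jump to $X\pm e_i$ at rate $N^2a_i(\eta_s(X))$. This is the usual second-class particle. Since $g_i(k)+a_i(k)=g_i(k+1)$, the sum $\eta+\delta_X$ is again a zero-range process. The conditional generator of $X$ is $\A$, so
\[
u_s(x)=\E\Big[G(X_t)+\sum_i\int_s^t\phi_{i,r}(X_r)\,a_i(\eta_r(X_r))\,dr\ \Big|\ \eta,\ X_s=x\Big].
\]
Let $V_s(\zeta)$ be the expectation of \eqref{F}, with the integral restricted to $[s,t]$, for the process started from $\zeta$ at time $s$. The last formula gives
\[
V_s(\zeta+\delta_x)-V_s(\zeta)=N^{-d/2}U_s(x,\zeta),
\]
and in particular \eqref{vd}. When a particle moves from $x$ to $y$, the martingale $\E[F|(\eta_r)_{r\le s}]$ therefore jumps by
\[
N^{-d/2}\big(U_s(y,\eta_{s-}-\delta_x)-U_s(x,\eta_{s-}-\delta_x)\big).
\]
The isometry for compensated jump martingales gives \eqref{dyn}.

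\step2{The initial law.}
There are $C$ and $\vartheta<1$ such that $\theta_\alpha(j+l)\le C\vartheta^l\theta_\alpha(j)$ for all $j,l\ge0$ and $\alpha\le\alpha_+$. In case (A) the ratio is at most $\prod_{n\le l}\varphi_+/g(n)$, and the Poisson case is the same with $g(n)=n$. Hence
\[
\theta_\alpha(k)^{\frac12}|f(k)-f(0)|\lesssim\sum_{j<k}\vartheta^{\frac{k-j}2}\theta_\alpha(j)^{\frac12}|f(j+1)-f(j)|.
\]
Young's convolution inequality yields $\Var_{\theta_\alpha}f\lesssim\sum_j\theta_\alpha(j)|f(j+1)-f(j)|^2$. Tensorization of the variance, \eqref{vd} and Jensen's inequality give \eqref{init}.

\step3{Restoring the missing particle in case {\rm(A)}.}
The density of the initial law with respect to $\nu$ is
\[
f_0(\eta)=c\prod_x\big(\Phi(\rho_0(\tfrac xN))/\varphi_+\big)^{\eta(x)},
\]
a nonincreasing function of $\eta$. By reversibility, the density at time $s$ is $f_s=e^{sN^2L}f_0$. It is nonincreasing too, by the coupling of Step~1. (Monotone densities are propagated in a similar way in \cite{PW}.) By \eqref{theta}, for every $H\ge0$,
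\[
\E\big[g(\eta_s(x))H(\eta_s-\delta_x)\big]=\varphi_+\int H(\eta)f_s(\eta+\delta_x)\,d\nu\le\varphi_+\E H(\eta_s).
\]
With Jensen's inequality, this bounds \eqref{dyn} by $2\varphi_+\|\nabla(u-w)\|_2^2$. Adding \eqref{init} gives \eqref{varA}.\qed

\subsection{Proof of Lemmas~\ref{L:states} and \ref{L:LE}}
We use the construction of \cite{Andjel}, in which the dependence of the rates on $i$ plays no role. The process on $\Z^d$ is defined on configurations with $\|\eta\|_*=\sum_xe^{-|x|}|\eta(x)|<\infty$, as the monotone limit of finite systems. All initial conditions are driven by the same independent marked Poisson clocks (the basic coupling).

In this coupling, discrepancies between two copies are never created. They move at bounded rates, and opposite ones annihilate when they meet. Consequently, two copies differ somewhere in a given bounded space-time box with probability at most $C\|\eta_0-\eta_0'\|_*$. Likewise, the process on a large torus agrees with the process on $\Z^d$ in such a box with high probability. So expectations of local functionals are continuous in the initial configuration and pass to the limit $N\to\infty$. Laws with $\sup_x\E\eta(x)\le C$ form a tight family for $\|\cdot\|_*$.

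\step1{Stationary couplings are ordered.}
This is the coupling argument of Liggett and Andjel \cite{Liggett,Andjel}. In a translation-invariant coupling with finite densities, $\E|\eta_r(0)-\eta_r'(0)|$ decreases at twice the annihilation rate per site. If the coupling is stationary, this rate is zero. So every finite pattern of $(\eta,\eta')$ that allows an annihilation has probability zero. By stationarity, the same holds for every pattern that leads to such a pattern by finitely many transitions of positive rate.

Suppose a pattern has $\eta(x)>\eta'(x)$ and $\eta(y)<\eta'(y)$, and take a path from $x$ to $y$. Let $x$ send particles to the next site until an $\eta$-particle jumps alone. This is possible at the latest when $\eta'(x)=0$. Continuing along the path produces an annihilation. Hence almost surely $\eta\le\eta'$ or $\eta\ge\eta'$.

\step2{Classification of states.}
Let a superscript $\ell$ denote the moving average over a cube of side $\ell$. For a local function $f$, let $\hat f$ be its spatial average over $\Z^d$, and let $\varrho=\lim_\ell\eta^\ell$. These limits exist by the ergodic theorem. The clocks are independent in space, so $\hat f(\eta_r)$ and $\varrho(\eta_r)$ are almost surely translation-invariant functions of $\eta_0$. The mean density is conserved conditionally on any translation-invariant event, and therefore $\varrho(\eta_r)=\varrho(\eta_0)$.

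Start the coupled process from any translation-invariant coupling of two states. Limit points of its Ces\`aro means are stationary, and by Step~1 they satisfy $\E|\eta(0)-\eta'(0)|=\E|\eta^\ell(0)-\eta'^\ell(0)|$ for all $\ell$. The marginals do not depend on time, so we may pass to the limit and then let $\ell\to\infty$:
\begin{equation}\label{couple}
\lim_{r\to\infty}\E|\eta_r(0)-\eta'_r(0)|=\E|\varrho(\eta_0)-\varrho(\eta_0')|.
\end{equation}

Apply this to two copies of one state that have the same $\varrho$ and are conditionally independent given $\varrho$. For bounded local $f$ we get $\hat f(\eta_r)-\hat f(\eta'_r)\to0$ in $L^1$. These two variables are conditionally independent and identically distributed given $\varrho$, with a law that does not depend on $r$. So $\hat f$ is a function of $\varrho$. Conditioning on $\varrho$ therefore decomposes the state into spatially ergodic states.

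By \eqref{couple}, ergodic states are determined by their densities and are ordered. The ordered coupling of $\nu_\alpha$ and $\nu_{\alpha'}$ has $\E\|\eta-\eta'\|_*\le C|\alpha-\alpha'|$. This gives the continuity of $\alpha\mapsto\mathbf E_\alpha\Psi$.

Let $\mathcal R\ni0$ be the set of densities of ergodic states. In case (A), the product measures show that $\mathcal R=[0,\infty)$. In case (B) this is proved in Step~4. Until then we extend $\Phi_i(\alpha)-\alpha$ from $\mathcal R$ to a $\kappa$-Lipschitz function on $[0,\infty)$.

\step3{Convergence of block averages.}
We use the $H^{-1}$ method of \cite{CY,FS}. Equation \eqref{hydro} is uniformly parabolic and in divergence form. Smoothing the data and using the maximum principle and Nash's continuity estimate \cite{LSU}, we obtain a continuous distributional solution with $\min\rho_0\le\rho\le\max\rho_0$. The argument below applies to any nonnegative continuous solution, so it also proves uniqueness.

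Choose $(s,x)$ uniformly in $[0,T]\times\T_N$. It suffices to work along a subsequence on which the law of $(s,x/N,\eta_s(x+\cdot))$ converges. Shifting $x$ by $O(1)$ or $s$ by $O(N^{-2})$ does not affect the limit. So, conditionally on the first two coordinates, the limit is a state. By Step~2 and the ergodic theorem,
\begin{equation}\label{oneblock}
g_i(\eta)^\ell-\Phi_i(\eta^\ell)\to0\quad\text{in probability, as $N\to\infty$ and then $\ell\to\infty$}.
\end{equation}

Let a subscript $\e$ denote spatial mollification on $\T$, and put $w=\eta^\ell-\rho_\e$. In the rest of this step, $o(1)$ refers to the limits $N\to\infty$, $\ell\to\infty$, $\e\to0$, in this order. Let $\Delta^{-1}$ vanish on constants, and set
\[
|w|_{-1}^2=-\langle w,\Delta^{-1}w\rangle,\qquad R_i=\Delta_i\Delta^{-1}.
\]
The $R_i$ are contractions of $L^2$, and $\sum_iR_iw=w-\langle1,w\rangle$. By conservation of mass, $\|\langle1,w\rangle\|_2=o(1)$.

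One jump changes $w$ by a function whose squared $|\cdot|_{-1}$-norm is at most $N^{-2-d}\ell^{-d}$. The expected total jump rate is $O(N^{2+d})$. Moreover, $\partial_s\rho_\e=\sum_i\Delta_i\Phi_i(\rho)_\e+O_\e(N^{-1})$. Dynkin's formula for $|w|_{-1}^2$ gives
\begin{equation}\label{H-1}
2\sum_i\E\int_0^T\big\langle R_iw,\ g_i(\eta)^\ell-\Phi_i(\rho)_\e\big\rangle\le\E|w_0|_{-1}^2-\E|w_T|_{-1}^2+o(1)(1+\|w\|_2).
\end{equation}
For the product law, $\E|w_0|_{-1}^2\lesssim\E|w_0|_2^2=o(1)$. For the stationary law, the two boundary terms cancel. Write
\[
g_i(\eta)^\ell-\Phi_i(\rho)_\e=\Phi_i(\eta^\ell)-\Phi_i(\rho_\e)+E_i.
\]

In case (A), the process is dominated by the stationary process with law $\nu$, so all moments of $\eta_s(x)$ are bounded. Hence $\|E_i\|_2=o(1)$ by \eqref{oneblock}, and \eqref{H-1} becomes $\E\int\langle w,\Phi(\eta^\ell)-\Phi(\rho_\e)\rangle=o(1)$. Since $\Phi$ is strictly increasing, $w\to0$ in probability, and so $\|w\|_2=o(1)$.

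In case (B), on the set $\{\eta^\ell\ge2\max\rho\}$ we have $|g_i(\eta)^\ell-\Phi_i(\eta^\ell)|\le2\kappa\eta^\ell\le4\kappa|w|$. On its complement we use \eqref{oneblock} and bounded convergence. Thus $\|E_i\|_2\le4\kappa\|w\|_2+o(1)$. Also $|\Phi_i(\eta^\ell)-\Phi_i(\rho_\e)-w|\le\kappa|w|$. So \eqref{H-1} gives
\[
(1-5d\kappa)\|w\|_2^2\le o(1)(1+\|w\|_2).
\]

In both cases we conclude that
\begin{equation}\label{blocks}
\|\eta^\ell-\rho\|_2+\sum_i\|g_i(\eta)^\ell-\Phi_i(\rho)\|_2=o(1).
\end{equation}

\step4{Conclusion.}
Estimate \eqref{blocks} implies \eqref{LLN}. It also shows that, for almost every macroscopic point $(s,y)$, the limiting state of Step~3 has $\varrho=\rho(s,y)$ almost surely. By Step~2, $\rho(s,y)\in\mathcal R$ and this state is $\nu_{\rho(s,y)}$. Taking constant profiles gives $\mathcal R=[0,\infty)$.

Finally, suppose that $\Psi$ depends on microscopic times in $[-R,R]$. Apply the Markov property at time $s-R/N^2$, discarding the times $s<R/N^2$. The continuity statement at the beginning of the proof then gives \eqref{LE}.\qed

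\subsection{Proof of Lemma~\ref{L:A}}

\step1{The coefficient does not vanish for long.}
We claim that for every $n$, uniformly in $x$ and $0\le s\le s'\le T$,
\begin{equation}\label{wait}
\E\exp\Big(-N^2\int_s^{s'}a(\eta_r(x))\,dr\Big)\le C_n\big(1+N^2(s'-s)\big)^{-n}.
\end{equation}
Dominate $\eta$ by the stationary process $\zeta$ with law $\nu$. Then $a(\eta(x))\ge g(1)1_{\zeta(x)=0}$. Take $x=0$, let $\tau=N^2(s'-s)$ be large, and let a bar denote the time average over $[s,s']$. Call an event \emph{likely} if its complement has probability $O(\tau^{-n})$ for all $n$. With $\beta_k=\overline{1_{\zeta(0)=k}}$, it suffices to show that $\beta_0\gtrsim\tau^{-1/6}$ is likely.

If $f=\zeta(y)$ or $f=1_{\zeta(0)\ge k}$, then for all finite $q\ge2$
\begin{equation}\label{burk}
\big(\E|\overline{Lf}|^q\big)^{1/q}\le C_q\tau^{-1/2}.
\end{equation}
Indeed, $f$ and $Lf$ have all moments under $\nu$. So do the increments of the Dynkin martingale over times at most $N^{-2}$, and Burkholder's inequality applies.

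Let $\pi_j$ be the law after $j$ steps of the simple random walk on $\T_N$ with holding probability $\frac12$, started at $0$. Let $\ell=\lceil\tau^{1/4}\rceil$. For $f=\frac1{4d}\sum_{j<\ell}\sum_y\pi_j(y)\zeta(y)$ we have
\[
Lf=\sum_y\pi_\ell(y)g(\zeta(y))-g(\zeta(0)).
\]
By \eqref{burk}, $\overline{Lf}=O(\tau^{-1/4})$ in every $L^q$. Since $\tau\le TN^2$, we have $\max\pi_\ell\lesssim\tau^{-1/8}$. By independence under $\nu$, the sum above equals $\varphi_++O(\tau^{-1/16})$ in every $L^q$. Hence the same is true of $\overline{g(\zeta(0))}$. Fix $k_0\ge1$ with $g(k_0+1)>\varphi_+$. Then $\sum_{k\le k_0}\beta_k\ge c$ is likely, for some $c>0$.

For $f=1_{\zeta(0)\ge k}$ we have
\[
Lf=J\,1_{\zeta(0)=k-1}-2d\,g(k)1_{\zeta(0)=k},\qquad J=\sum_{y\sim0}g(\zeta(y)).
\]
Let $\gamma=1/(6k_0)$. The variable $J1_{J>\tau^\gamma}$ is $O(\tau^{-1})$ in every $L^q$. By \eqref{burk}, it is likely that
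\[
2d\,g(1)\beta_k\le\tau^\gamma\beta_{k-1}+\tau^{-1/3}\qquad\text{for }1\le k\le k_0.
\]
Iterating gives $c\lesssim\tau^{1/6}(\beta_0+\tau^{-1/3})$, which proves \eqref{wait}.

\step2{An ordinary differential equation at each site.}
Write $a$ for $a(\eta_s(x))$. Let $v=Kf$ solve $N^{-2}\partial_sv=av-f$ with $v_t=0$, that is,
\[
Kf(s,x)=N^2\int_s^t\exp\Big(-N^2\int_s^{s'}a\Big)f(s',x)\,ds'.
\]
The exponential is at most $1$, so \eqref{wait} controls all its moments. H\"older's inequality in probability and Young's convolution inequality in time give
\begin{equation}\label{K}
\|Kf\|_q\lesssim\|f\|_{2q},\qquad q=1,2.
\end{equation}

\step3{Sources of the form $r=af$.}
We test the equation with $\Delta z$, as in the duality estimate of Pierre and Schmitt \cite{PS}:
\[
\frac d{ds}|\nabla z|_2^2=2\langle a\Delta z,\Delta z+f\rangle\ge|\sqrt a\,\Delta z|_2^2-\Lambda|f|_2^2.
\]
Integrating over $[s,t]$ and using $\partial_sz=-a(\Delta z+f)$, we obtain, for every trajectory,
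\begin{equation}\label{energy}
\sup_s\big(|z_s|_2^2+|\nabla z_s|_2^2\big)+\int_0^t\big(|a\Delta z|_2^2+|\partial_sz|_2^2\big)\lesssim\int_0^t|f|_2^2.
\end{equation}
By the definition of $K$, we have $\Delta z=K(a\Delta z-N^{-2}\Delta\partial_sz)$. The operator $N^{-2}\Delta$ is bounded uniformly in $N$. So \eqref{K} and \eqref{energy} give \eqref{A2}.

\step4{General sources.}
Let $v=Kr$. The field $\tilde z=z-N^{-2}v$ vanishes at time $t$ and solves
\[
(\partial_s+a\Delta)\tilde z=-a\,(v+N^{-2}\Delta v).
\]
By \eqref{K}, $\|v\|_2\lesssim\|r\|_4\lesssim\|r\|_p$. Hence \eqref{energy} gives \eqref{A1} for $\tilde z$. For the remaining term, $\|N^{-2}\nabla v\|_2\lesssim\|v\|_2$ and $|N^{-2}v_0(x)|\le\int_0^t|r(s,x)|\,ds$.\qed

\subsection{Proof of Lemma~\ref{lem:B-dummy}\iffalse\fi}\label{lem:B-dummy-section}
\makeatletter\@ifundefined{r@L:B}{}{\global\expandafter\let\csname r@lem:B-dummy\expandafter\endcsname\csname r@L:B\endcsname}\def\@currentlabel{3.2}\makeatother\label{lem:B-dummy}
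We use two standard facts about the discrete heat equation, both uniform in $N$.

The first is maximal regularity. If $(\partial_s+\Delta)z=-f$ and $z_t=0$, then for $1<q<\infty$
\[
\sum_i\Big(\int_s^t|\Delta_iz|_q^q\Big)^{1/q}\le C_{q,d}\Big(\int_s^t|f|_q^q\Big)^{1/q}.
\]
This follows from the Marcinkiewicz multiplier theorem and transference \cite{Grafakos}, applied to the symbol $\lambda_i/(\mathrm i\omega+\sum_j\lambda_j)$ with $\lambda_j=4\sin^2(\xi_j/2)$. The second is the heat kernel bound
\[
|e^{h\Delta}f|_\infty+|\nabla e^{h\Delta}f|_\infty\lesssim h^{-\frac12-\frac d{2p}}|f|_p,\qquad0<h\le T.
\]

Choose $\kappa\le\frac1{10d}$ such that $\kappa C_{q,d}\le\frac12$ for $q\in\{p,2p\}$. The solution of \eqref{z} solves the heat equation with $f=r+\sum_i(a_i-1)\Delta_iz$. For these two exponents, the space-time $L^q$-norm of $f$ is at most twice that of $r$. This gives \eqref{B2}. Duhamel's formula and H\"older's inequality in time give \eqref{B1}, since $\frac12-\frac{d+2}{2p}=\frac1{2p}$.

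We turn to \eqref{B3}. For $t-s\le1$, apply \eqref{B1} to $u-G$. For larger times, $|\Delta_iu|_2\le|\Delta u|_2$ and Poincar\'e's inequality give
\[
\frac d{ds}|\nabla u|_2^2=2\langle\Delta u,\A u\rangle\ge|\Delta u|_2^2\ge c|\nabla u|_2^2.
\]
So $|\nabla u_s|_2$ and $\int_s^{s+1}|\partial_su|_2^2$ decay exponentially in $t-s$. With $b=\langle1,u_{s+1}\rangle$, the same holds for $\sup_{[s,s+1]}|u-b|_2$. Since $|u|\le\sup|G|$, it also holds for $\sup_{[s,s+1]}|u-b|_p$. Now apply \eqref{B1} on $[s,s+1]$ to $(s+1-\cdot)(u-b)$, whose source is $u-b$.\qed

\subsection{Proof of Lemma~\ref{L:corr}}
Fix $i$, and define
\[
D_\alpha(c)=\inf_{\chi\in\mathcal C}\|\cL\chi+a_i(\eta_0(0))-c\|_{L^p(\mathbf P_\alpha)}.
\]
As an infimum of continuous functions, $D_\alpha(c)$ is upper semicontinuous in $\alpha$.

\step1{There is a constant $\bar a(\alpha)$ with $D_\alpha(\bar a(\alpha))=0$.}
For $\alpha=0$, take $\chi=0$ and $\bar a(0)=g_i(1)$. Let $\alpha>0$. It suffices to show that $\cL\mathcal C+\R$ is dense in $L^p(\mathbf P_\alpha)$, because the sum of a closed subspace and a line is closed. We use the classical uniqueness argument for invariant densities, cf.~\cite{PV}.

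Let $m\in L^{p/(p-1)}$ annihilate $\cL\mathcal C$ and the constants. Testing with the generators of $\mathcal C$ shows that the stationary field $m(r,x)=m\circ\tau_{r,x}$ has a version that is absolutely continuous in $r$ and solves
\begin{equation}\label{m}
\partial_rm(r,x)=\sum_{j,\pm}\big((a_jm)(r,x\pm e_j)-(a_jm)(r,x)\big).
\end{equation}
Since $a_j\ge0$, the positive part $m^+$ satisfies \eqref{m} with $\le$. Both sides have expectation zero by stationarity, so $m^+$ satisfies \eqref{m} with equality.

In particular $\partial_rm^+\ge-Cm^+$. So the event $\{m(r,x)>0\}$ increases with $r$, and by stationarity it is almost surely independent of $r$. Each $a_j(\eta_r(x))$ is almost surely positive on a set of times of positive measure. This is clear in case (B), and in case (A) it follows from \eqref{wait} as $N\to\infty$. Equation \eqref{m} for $m^+$ then carries positivity from $x$ to its neighbors. Thus $\{m>0\}$ is invariant under spatial shifts.

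The measure $\mathbf P_\alpha$ is ergodic under these shifts, since on every half-line of times it is a factor of $\nu_\alpha$ and independent clocks. Hence $m>0$ almost surely or $m\le0$ almost surely. As $\mathbf E_\alpha m=0$, we get $m=0$.

\step2{Continuity of $\bar a$.}
Start the process on $\T_N$ from the product law with $\rho_0\equiv\alpha>0$. Let $u$ solve $(\partial_s+\A)u=-a_i(\eta_s)$ with $u_1=0$. For $c\in\R$ and $\chi\in\mathcal C$, the field $z=u-c(1-s)-N^{-2}\chi^N$ satisfies
\[
(\partial_s+\A)z=-\big((\cL\chi)^N+a_i(\eta)-c\big),\qquad z_1=O(N^{-2}).
\]
By \eqref{LE}, and by \eqref{A1} or \eqref{B1},
\begin{equation}\label{ident}
\limsup_N\big(\E|u_0-c|_2^2\big)^{1/2}\le C\,D_\alpha(c),
\end{equation}
with $C$ uniform for bounded $\alpha$. Using this also with $c=\bar a(\alpha)$, we find $|\bar a(\alpha)-c|\le CD_\alpha(c)$. Take $c=\bar a(\alpha_0)$ and let $\alpha\to\alpha_0$. Upper semicontinuity shows that $\bar a$ is continuous at every $\alpha_0\ge0$.

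\step3{Identification of $\bar a$.}
For the process of Step~2, let $\Phi_i^N(\alpha)=\E\int_0^1\langle1,g_i(\eta_s)\rangle\,ds$. By \eqref{LLN}, $\Phi_i^N\to\Phi_i$ pointwise. For Lipschitz $f$, summation by parts gives
\[
\frac d{d\alpha}\sum_k\theta_\alpha(k)f(k)=\sum_k\theta_\alpha(k)\,b_\alpha(k)\big(f(k+1)-f(k)\big),\qquad b_\alpha(k)=\frac{\partial_\alpha\theta_\alpha((k,\infty))}{\theta_\alpha(k)}.
\]
Here $b_\alpha\ge0$, because the family $\theta_\alpha$ is stochastically increasing. Choosing $f(k)=k$ shows that $b_\alpha$ has mean $1$. Applying this formula at each site and using \eqref{vd}, we obtain
\[
(\Phi_i^N)'(\alpha)=\E\langle b_\alpha(\eta_0),u_0\rangle.
\]
We have $0\le u_0\le\sup a_i$, and $b_\alpha(\eta_0(x))$ has a fixed integrable law. By \eqref{ident}, $(\Phi_i^N)'(\alpha)\to\bar a(\alpha)$, with a bound uniform in $N$ and $\alpha$. Integrating in $\alpha$ gives $\Phi_i'=\bar a$.\qed

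\end{document}
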